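# Frobenius congruences and the Northcott property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the anticyclotomic $\mathbb Z_\ell$-extension of an imaginary quadratic field contains only finitely many numbers of bounded height. The same holds for large composita of ring class fields, which answers a question of Pottmeyer. More generally, a finitely ramified, virtually abelian Galois extension of $\mathbb Q$ has this finiteness property if and only if it contains no cyclotomic $\mathbb Z_\ell$-extension. These results follow from a criterion in which, unlike that of Bombieri and Zannier, the size of the residue degrees plays no role. The main step is a finiteness theorem for tuples of algebraic numbers that are closed under Frobenius congruences, with a height threshold independent of the length of the tuple.

## 1. Introduction

Let $h$ be the absolute logarithmic Weil height. Following Bombieri and Zannier [BZ], a field $L\subseteq\overline{\mathbb Q}$ has the *Northcott property* (N) if $\{\alpha\in L:h(\alpha)\le T\}$ is finite for every $T$. Property (N) implies that every endomorphism of $\mathbb P^n$ of degree at least two has only finitely many preperiodic points over $L$. It also implies the dynamical Bogomolov properties and the Narkiewicz properties studied in [Po]. Bombieri asked for workable conditions implying (N); see [W2, Problem 1].

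### Known results

Widmer's survey [W2] lists three criteria for fields of infinite degree.

1. **Finite exponent.** An abelian extension of finite exponent of a number field has (N) [BZ].
2. **Large discriminants.** A field whose finite subextensions have sufficiently large relative discriminants has (N) [W1, W2].
3. **Splitting.** If $L/\mathbb Q$ is Galois, then by [BZ]
$$\liminf_{\alpha\in L}h(\alpha)\ \ge\ \frac12\sum_p\frac{\log p}{e_p(p^{f_p}+1)}.\tag{1}$$
The sum is over the primes of finite local degree, with ramification index $e_p$ and residue degree $f_p$. Only primes with $f_p=1$ can make it diverge. Checcoli and Fehm [CF] constructed infinite extensions for which it diverges. They also showed that finiteness of all local degrees does not imply (N).

Bombieri and Zannier asked whether the compositum $\mathbb Q^{(d)}$ of all fields of degree at most $d$ has (N). A positive answer is announced in the preprint [Ca], and later partial results appear in [MTWY]. We use neither. That question concerns Galois groups of finite exponent, whereas our main examples have infinite exponent.

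None of the three criteria applies to an anticyclotomic $\mathbb Z_\ell$-extension. Its exponent is infinite, the second criterion requires infinitely many ramified primes, and the sum in (1) converges.

Pottmeyer [Po, Example 4.6] considered the following related fields. Let $K$ be imaginary quadratic, let $S$ be an infinite set of primes inert in $K$, and let $F_S$ be the compositum of the ring class fields of conductor $p^n$, for all $n$ and all inert $p\notin S$. He proved that $F_S$ has the strong Bogomolov property for the canonical height of every rational map of degree at least two, and asked whether it has (N) [Po, Question 4.9]. In general the former property is strictly weaker than (N) [Fe].

### New results

A Galois extension is *virtually abelian* if its Galois group has an open abelian subgroup.

**Theorem A.** *Let $L/\mathbb Q$ be a virtually abelian Galois extension ramified at only finitely many primes. The following are equivalent.*

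1. *$L$ has (N).*
2. *$L$ does not contain the cyclotomic $\mathbb Z_\ell$-extension of $\mathbb Q$ for any prime $\ell$.*
3. *$L\cap\mathbb Q^{\rm ab}$ is a number field.*

To my knowledge, this gives the first fields of infinite degree that have (N) and are ramified at only finitely many primes.

Call a set $\mathcal P$ of primes of a number field *thick* if
$$\sum_{\mathfrak p\in\mathcal P}\frac{\log N\mathfrak p}{N\mathfrak p}=\infty .$$
Every set of positive Dirichlet density is thick, and so are some sets of density zero. Our general criterion is the following.

**Theorem B.** *Let $k$ be a number field, $L/k$ a Galois extension, and $K/k$ a finite Galois subextension such that $L/K$ is abelian. Suppose that there are an integer $e$ and a thick set $\mathcal P$ of primes of $k$ such that each $\mathfrak p\in\mathcal P$*

- *splits completely in $K$,*
- *has ramification index at most $e$ in $L$, and*
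- *has finite local degree in $L\cap k^{\rm ab}$.*

*Then $L$ has (N).*

The primes of $\mathcal P$ may have infinite local degree in $L$. The case $K=k$ reads as follows.

**Corollary 1.** *An abelian extension of a number field has (N) if, at a thick set of primes, its ramification indices are bounded and its residue degrees are finite.*

No bound on the residue degrees is required. An abelian extension of finite exponent has bounded local degrees, so Corollary 1 contains the first criterion above.

**Corollary 2.** *Let $K/k$ be a quadratic extension of number fields. Let $L/K$ be an abelian extension, Galois over $k$, such that the nontrivial element of $\operatorname{Gal}(K/k)$ acts on $\operatorname{Gal}(L/K)$ by inversion. If the primes of $k$ that split in $K$ and are unramified in $L$ form a thick set, then $L$ has (N). In particular, the following fields have (N):*

1. *the anticyclotomic $\mathbb Z_\ell^{\,g}$-extension of any CM field of degree $2g$;*
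2. *the compositum of all ring class fields of an imaginary quadratic field whose conductors have no split prime factor.*

The second field contains every $F_S$. Thus **Pottmeyer's question has a positive answer**, for every set $S$.

The method also works when the base field varies. For a negative discriminant $D$, let $H_D$ be the ring class field of the order of discriminant $D$. Let $m(D)$ be the least height of a generator of $H_D$ over $\mathbb Q(\sqrt D)$.

**Theorem C.** *For every $T$, the negative discriminants $D$ with $m(D)\le T$ have density zero.*

All these results come from a statement that involves no Galois groups. Let $v_p$ be the valuation of $\overline{\mathbb Q}_p$ with $v_p(p)=1$. Let $\alpha,\beta\in\mathbb P^1(M)$, where $M$ is a number field. For each embedding $\iota:M\to\overline{\mathbb Q}_p$, write $\iota\alpha=(a_0:a_1)$ and $\iota\beta=(b_0:b_1)$ with $\min_i v_p(a_i)=\min_i v_p(b_i)=0$. Put
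$$c_p(\alpha,\beta)=\frac1{[M:\mathbb Q]}\sum_\iota\min\{1,\ v_p(b_0a_1^p-b_1a_0^p)\}\in[0,1].$$
This is independent of all choices. It measures how much of the congruence $\beta\equiv\alpha^p \pmod p$ holds. For a finite set $S$ of primes, put
$$w(S)=\sum_{p\in S}\frac{\log p}{p}.$$

**Theorem D.** *For every $\theta\in(0,1]$ there is a constant $C(\theta)$ with the following property. Let $T\ge0$ and $n\ge1$, and let $S$ be a finite set of primes with $w(S)>C(\theta)(T+1)$. Then only finitely many $(x_1,\dots,x_n)\in\mathbb P^1(\overline{\mathbb Q})^n$ satisfy both of the following conditions:*

*(a) $h(x_i)\le T$ for every $i$;*

*(b) for every $i$ and every $p\in S$, there is a $j$ with $c_p(x_i,x_j)\ge\theta$.*

The essential point is that $C(\theta)$ does not depend on $n$. In our applications $n$ can be exponential in $|S|$, or much larger.

### The idea

Suppose that there are infinitely many such tuples, and let $Y$ be a positive-dimensional component of their Zariski closure. We have no control over the degree of $Y$ or over its reduction at the primes of $S$.

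If $Y$ is a curve, choose a coordinate $x_i$ of largest degree on $Y$. On a component of the reduction modulo $p$ where $x_j=x_i^p$, the degree of $x_j$ is $p$ times that of $x_i$. Such components therefore carry at most a fraction $1/p$ of the degree of $x_i$. Yet a proportion at least $\theta$ of the conjugates of our points reduce to the locus $x_j=x_i^p$. This failure of equidistribution costs height of order $(\log p)/p$, and the costs at different primes add up. In higher dimension we choose a coordinate projection of largest degree, and we arrange the estimates so that the dimension cancels.

The use of Frobenius congruences to bound heights goes back to Dobrowolski [Do], and was developed for infinite extensions in [AD, AZ, BZ]. Perturbing a metric in Zhang's inequality is the method of Szpiro, Ullmo and Zhang [SUZ], used at finite places by Chambert-Loir [CL]. Ferraguti and Pagano [FP] study abelian points whose canonical height tends to zero. They too pass to a curve containing pairs of conjugates and compare its degrees with those of the Frobenius graph. Here the heights are merely bounded, and there is no dynamical system to constrain $Y$.

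## 2. Arithmetic intersection theory

We use the following standard facts [BGS, Z1, Z2]. Line bundles are written additively and may have rational coefficients. Intersection numbers are extended multilinearly to real coefficients.

Let $\mathcal Y$ be a normal integral scheme, projective and flat over $\mathbb Z$, whose generic fibre $\mathcal Y_{\mathbb Q}$ has dimension $r\ge1$. Intersection numbers on $\mathcal Y_{\mathbb Q}$ are degrees over $\mathbb Q$. Those on the fibre $\mathcal Y_p$ are degrees over $\mathbb F_p$. We write $[\mathcal Y_p]$ for the cycle of the fibre, with multiplicities.

A hermitian line bundle $\overline{\mathcal L}$ defines a height $h_{\overline{\mathcal L}}$ on the closed points of $\mathcal Y_{\mathbb Q}$, normalized by the degree of the point. A metric is *semipositive* if it is a uniform limit of smooth metrics with semipositive curvature.

**(F1)** The intersection number of $r$ line bundles on $\mathcal Y$ with $[\mathcal Y_p]$ equals their intersection number on $\mathcal Y_{\mathbb Q}$. The intersection number of $r$ nef classes on $\mathcal Y_p$ with an effective $r$-cycle is nonnegative.

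**(F2)** Let $E$ be a Cartier divisor supported on $\mathcal Y_p$, and let $\overline E$ denote $\mathcal O(E)$ with the trivial metric at infinity. Then
$$\overline{\mathcal L}^{\,r}\cdot\overline E=(\mathcal L^r\cdot E)\log p .$$

**(F3)** Give $\mathcal O(1)$ on $\mathbb P^1_{\mathbb Z}$ the metric $\|s\|=|s|/\max(|X_0|,|X_1|)$. This metric is semipositive, and its height is $h$. Any arithmetic intersection number of $r+1$ pullbacks of this bundle to $\mathcal Y$ is nonnegative, since the bundle is generated by sections of norm at most one.

**(F4) Zhang's inequality** ([Z2, Theorem 1.10]; see also [Z1, Theorem 5.2]). Suppose that $\mathcal L$ is ample on $\mathcal Y_{\mathbb Q}$ and nef on every fibre $\mathcal Y_p$, and that its metric is semipositive. If the closed points with $h_{\overline{\mathcal L}}\le U$ are Zariski dense in $\mathcal Y_{\mathbb Q}$, then
$$U\ \ge\ \frac{\overline{\mathcal L}^{\,r+1}}{(r+1)\,\mathcal L_{\mathbb Q}^{\,r}}.$$

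We do not assume that $\mathcal Y_{\mathbb Q}$ is geometrically integral. Being normal, it is geometrically integral over its field of constants, and the displayed formula is the usual inequality over that field, with absolute heights.

## 3. A lemma on weights

The next lemma is what makes the final estimate independent of the dimension.

**Lemma 3.** *Let $1\le r\le n$, and let*
$$V(z_1,\dots,z_n)=\sum_{|I|=r}\delta_I\prod_{i\in I}z_i$$
*be a nonzero polynomial with all $\delta_I\ge0$, where $I$ runs over the $r$-element subsets of $\{1,\dots,n\}$. Choose $B$ with $\delta_B$ maximal. Let $\gamma>0$, and let $b_1,\dots,b_n>0$ satisfy*
$$\beta:=\sum_jb_j\le\gamma^2r/16 .$$
*Put $a=\mathbf 1_B+b$, where $\mathbf 1_B$ is the indicator vector of $B$, and put $d_j=(\partial_jV)(a)/V(a)$. Then*
$$0\le d_j\le 1/a_j\quad\text{for all }j,\qquad\text{and}\qquad \sum_{i\in B}(1-d_i)\le\gamma r .$$

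*Proof.* The first assertion holds because $V$ has nonnegative coefficients and degree at most one in each variable.

For the second, write
$$f(\lambda)=V(\lambda\mathbf 1_B+b)=\sum_{m=0}^rf_m\lambda^{r-m}.$$
All $f_m$ are nonnegative, and $f(1)\ge f_0=\delta_B>0$. A term contributing to $f_m$ is determined by the $r-m$ indices in $B$ that supply a factor $\lambda$ and the $m$ indices that supply a factor $b_j$. By the maximality of $\delta_B$,
$$f_m\le\delta_B\binom rm\frac{\beta^m}{m!}\le\delta_B\frac{(r\beta)^m}{(m!)^2}.$$
Set
$$\mu=\sum_{i\in B}(1-d_i)=r-\frac{f'(1)}{f(1)}=\sum_m m\,\frac{f_m}{f(1)}.$$
Jensen's inequality and the bound $\exp(1)<4$ give
$$\exp(\mu)\le\sum_m 4^m\frac{f_m}{f(1)}\le\sum_{m\ge0}\frac{(4r\beta)^m}{(m!)^2}\le\Bigl(\sum_{m\ge0}\frac{(2\sqrt{r\beta})^m}{m!}\Bigr)^2=\exp(4\sqrt{r\beta}).$$
Hence $\mu\le4\sqrt{r\beta}\le\gamma r$. ∎

## 4. Proof of Theorem D

We first prove an explicit statement for sets $S$ with a small sum of reciprocals.

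**Proposition 4.** *Let $\gamma\in(0,1/4]$ be rational, and let $S$ be a finite set of primes with $\sum_{p\in S}1/p\le\gamma^3/32$. Suppose that, for some $n$, infinitely many $n$-tuples satisfy (a) and (b) with $\theta=4\gamma$. Then*
$$T\ge\tfrac12\gamma^2\,w(S).$$

*Proof.* There are only finitely many ways to choose the indices in (b). We may therefore fix a function $j(i,p)$ and an infinite set $\mathcal X$ of tuples satisfying (a) and
$$c_p(x_i,x_{j(i,p)})\ge4\gamma\qquad(1\le i\le n,\ p\in S).\tag{2}$$
The Zariski closure of $\mathcal X$ in the scheme $(\mathbb P^1_{\mathbb Q})^n$ has an irreducible component $Y$ of dimension $r\ge1$. The points of $\mathcal X$ lying on $Y$ are dense in $Y$.

**Step 1. A model.** Let $\mathcal Y_0$ be the closure of $Y$ in $(\mathbb P^1_{\mathbb Z})^n$, with its reduced structure. Let $(X_{i,0}:X_{i,1})$ be the coordinates on the $i$-th factor. Let $\overline H_i$ be the pullback from that factor of the bundle in (F3). We keep this notation for further pullbacks.

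For each $i$ and each $p\in S$, with $j=j(i,p)$, consider the section
$$s_{i,p}=X_{j,0}X_{i,1}^p-X_{j,1}X_{i,0}^p$$
of $pH_i+H_j$. We allow $j=i$, and we allow $s_{i,p}$ to vanish identically on $Y$. Let $\mathcal I_{i,p}$ be the ideal sheaf on $\mathcal Y_0$ generated locally by $p$ and $s_{i,p}$.

Let $\mathcal Y$ be the normalization of the blow-up of $\mathcal Y_0$ along the product of all the $\mathcal I_{i,p}$. It is integral, and projective and flat over $\mathbb Z$. Its generic fibre is the normalization of $Y$. On $\mathcal Y$ we have
$$\mathcal I_{i,p}\mathcal O_{\mathcal Y}=\mathcal O(-E_{i,p})$$
for effective Cartier divisors $E_{i,p}$. They have the following properties, where again $j=j(i,p)$.

(i) *We have $0\le[E_{i,p}]\le[\mathcal Y_p]$ as cycles.* This holds because $p\in\mathcal I_{i,p}$.

(ii) *The bundle $N_{i,p}=pH_i+H_j-E_{i,p}$ is globally generated.* It is generated by $s_{i,p}$ and the sections $pu$, where $u$ runs over the monomial sections of $pH_i+H_j$.

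(iii) *If $Z$ is an irreducible component of the support of $E_{i,p}$, with its reduced structure, then $H_j|_Z\cong pH_i|_Z$.* Indeed, $s_{i,p}$ vanishes on $Z$. So on $Z$ the $j$-th projection is the $i$-th projection followed by $(X_0:X_1)\mapsto(X_0^p:X_1^p)$.

(iv) *If $y\in\mathcal Y(\overline{\mathbb Q})$ lies above $(x_1,\dots,x_n)$, then $h_{\overline E_{i,p}}(y)=c_p(x_i,x_j)\log p$.* To see this, extend $y$ to a morphism $\operatorname{Spec}\mathcal O_M\to\mathcal Y$ for some number field $M$. The height is $[M:\mathbb Q]^{-1}$ times the logarithm of the norm of the pullback of $\mathcal I_{i,p}$. Locally this pullback is generated by $p$ and the value of $s_{i,p}$ at normalized coordinates, which gives the formula.

**Step 2. The weights.** For $|I|=r$, let $\delta_I\ge0$ be the intersection number $\prod_{i\in I}H_i$ on $\mathcal Y_{\mathbb Q}$. Since $H_i$ is pulled back from $\mathbb P^1$, every geometric intersection number containing $H_i$ twice is zero. This is true both on the generic fibre and on any $r$-cycle in a closed fibre. Hence, on $\mathcal Y_{\mathbb Q}$,
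$$\Bigl(\sum_jz_jH_j\Bigr)^r=r!\,V(z),\qquad V(z)=\sum_{|I|=r}\delta_I\prod_{i\in I}z_i.\tag{3}$$
The polynomial $V$ is nonzero because $\sum_j H_j$ is ample on $\mathcal Y_{\mathbb Q}$.

Choose $B$ with $\delta_B$ maximal, and put
$$b_j=\frac{\gamma^2r}{32n}+\sum_{\substack{(i,p)\in B\times S\\ j(i,p)=j}}\frac1{\gamma p},\qquad a=\mathbf 1_B+b .$$
Then
$$\sum_jb_j=\frac{\gamma^2r}{32}+\frac r\gamma\sum_{p\in S}\frac1p\le\frac{\gamma^2r}{16}.$$
So Lemma 3 applies, and $\sum_ja_j\le2r$. For $i\in B$ and $p\in S$ we have $a_i\ge1$ and $a_{j(i,p)}\ge1/(\gamma p)$. With $d_j$ as in the lemma, it follows that
$$d_i\le1,\qquad d_{j(i,p)}\le\gamma p\qquad(i\in B,\ p\in S),\qquad\qquad\sum_{i\in B}(1-d_i)\le\gamma r.\tag{4}$$

For $0\le t\le1$ define
$$\overline{\mathcal L}_t=\sum_{j=1}^na_j\overline H_j-t\sum_{p\in S}\frac\gamma p\sum_{i\in B}\overline E_{i,p}.$$
Its metric is semipositive. Its restriction to $\mathcal Y_{\mathbb Q}$ is ample and independent of $t$. Let $\Delta>0$ be the top self-intersection number of this restriction. By (F1), and by differentiating (3), we get for every $p$ and $j$
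$$\mathcal L_t^r\cdot[\mathcal Y_p]=\Delta,\qquad r\,H_j\cdot\mathcal L_t^{r-1}\cdot[\mathcal Y_p]=d_j\Delta.\tag{5}$$

**Step 3. Nefness on the fibres.** For $p\notin S$, the restriction of $\mathcal L_t$ to $\mathcal Y_p$ is $\sum_j a_jH_j$, which is nef. For $p\in S$, put $\nu_j=\#\{i\in B:j(i,p)=j\}$. On $\mathcal Y_p$ we have
$$\mathcal L_t=(1-t\gamma)\sum_{i\in B}H_i+\sum_j\Bigl(b_j-\frac{t\gamma\nu_j}p\Bigr)H_j+\frac{t\gamma}p\sum_{i\in B}N_{i,p}.\tag{6}$$
Since $b_j\ge\nu_j/(\gamma p)$, all coefficients are nonnegative. By (ii), $\mathcal L_t$ is nef on $\mathcal Y_p$. Formula (6) also shows that $\mathcal L_t-(1-\gamma)H_i$ is nef on $\mathcal Y_p$ for each $i\in B$.

**Step 4. The Frobenius components have small degree.** We claim that
$$\sum_{i\in B}\mathcal L_t^r\cdot E_{i,p}\le3\gamma r\Delta\qquad(p\in S,\ 0\le t\le1).\tag{7}$$

Fix $i\in B$ and put $j=j(i,p)$. Write $[\mathcal Y_p]=Z'+Z''$, where $Z'$ consists of the components contained in the support of $E_{i,p}$, taken with their full multiplicities in the fibre. Both cycles are effective. By (iii), nefness, (5) and (4),
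$$r\,H_i\cdot\mathcal L_t^{r-1}\cdot Z'=\frac rp\,H_j\cdot\mathcal L_t^{r-1}\cdot Z'\le\frac{d_j}p\,\Delta\le\gamma\Delta .$$
Subtracting this from the second identity in (5), taken for the index $i$, gives
$$r\,H_i\cdot\mathcal L_t^{r-1}\cdot Z''\ge(d_i-\gamma)\Delta .$$

By Step 3 we can write $\mathcal L_t=(1-\gamma)H_i+R$ on $\mathcal Y_p$, with $R$ nef. Intersection numbers containing $H_i$ twice vanish, so
$$\begin{aligned}
\mathcal L_t^r\cdot Z''&=R^r\cdot Z''+r(1-\gamma)\,H_i\cdot\mathcal L_t^{r-1}\cdot Z''\\
&\ge(1-\gamma)(d_i-\gamma)\Delta\\
&\ge(d_i-2\gamma)\Delta .
\end{aligned}$$
The last inequality uses $d_i\le1$. By (i) we have $[E_{i,p}]\le Z'$, and therefore
$$\mathcal L_t^r\cdot E_{i,p}\le\mathcal L_t^r\cdot Z'=\Delta-\mathcal L_t^r\cdot Z''\le(1-d_i+2\gamma)\Delta .$$
Summing over $i\in B$ and using (4) proves (7).

**Step 5. Comparison of heights.** By multilinearity, (F2) and (7),
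$$\frac{d}{dt}\,\overline{\mathcal L}_t^{\,r+1}=-(r+1)\sum_{p\in S}\frac{\gamma\log p}p\sum_{i\in B}\mathcal L_t^r\cdot E_{i,p}\ \ge\ -3(r+1)\gamma^2r\Delta\,w(S).$$
By (F3), $\overline{\mathcal L}_0^{\,r+1}\ge0$. Integrating from $0$ to $1$ gives
$$\frac{\overline{\mathcal L}_1^{\,r+1}}{(r+1)\Delta}\ge-3\gamma^2r\,w(S).\tag{8}$$

On the other hand, let $y$ be a point of $\mathcal Y_{\mathbb Q}$ above a tuple in $\mathcal X$. By (a), (2) and (iv),
$$h_{\overline{\mathcal L}_1}(y)=\sum_ja_jh(x_j)-\sum_{p\in S}\frac{\gamma\log p}p\sum_{i\in B}c_p(x_i,x_{j(i,p)})\le2rT-4\gamma^2r\,w(S).$$
These points are Zariski dense, and Steps 2 and 3 verify the other hypotheses of (F4). Together with (8), this gives
$$2rT-4\gamma^2r\,w(S)\ge-3\gamma^2r\,w(S).$$
Dividing by $2r$ proves the proposition. ∎

*Proof of Theorem D.* Choose a positive rational $\gamma\le\theta/4$, and put $\eta=\gamma^3/32$. Suppose that infinitely many tuples satisfy (a) and (b).

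Let $S'$ consist of the largest elements of $S$, taking as many as possible subject to $\sum_{p\in S'}1/p\le\eta$. Condition (b) remains true for $S'$, so Proposition 4 gives $w(S')\le2T/\gamma^2$.

If $S'\ne S$, let $q=\max(S\setminus S')$. By Mertens' theorem,
$$w(S)\le w(S')+\log q+O(1),$$
with an absolute implied constant. If $q>2/\eta$, then $\sum_{p\in S'}1/p>\eta-1/q>\eta/2$, and so $w(S')\ge(\eta/2)\log q$. In all cases, therefore,
$$w(S)\le\Bigl(1+\frac2\eta\Bigr)\frac{2T}{\gamma^2}+\log\frac2\eta+O(1).$$
The right side is at most $C(\theta)(T+1)$ for a suitable $C(\theta)$. ∎

## 5. Applications to fields

Let $L/K$ be an abelian extension of a number field, and let $e\ge1$. Call $\tau\in\operatorname{Gal}(L/K)$ a *$(p,e)$-Frobenius element* if there is a prime $\mathfrak P$ of $K$ such that

- $K_{\mathfrak P}=\mathbb Q_p$;
- $\mathfrak P$ has ramification index at most $e$ in $L$;
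- $\tau$ fixes a place of $L$ above $\mathfrak P$ and induces $z\mapsto z^p$ on its residue field.

Since $L/K$ is abelian, the last condition then holds at every place above $\mathfrak P$. For such $\tau$ we have
$$c_p(\beta,\tau\beta)\ge\frac1{e[K:\mathbb Q]}\qquad\text{for all }\beta\in L.\tag{9}$$
Indeed, $M=K(\beta)$ contains $\tau\beta$, and exactly $[M:K]$ embeddings $M\to\overline{\mathbb Q}_p$ lie above $\mathfrak P$. For each of them, the expression $b_0a_1^p-b_1a_0^p$ can be formed in the completion of $M$, where it lies in the maximal ideal. Its valuation is therefore at least $1/e$.

The next proposition turns relations among Frobenius elements into finiteness. The fields $K$ and $L$ are allowed to vary.

**Proposition 5.** *Let $d,e,N$ be positive integers, let $T\ge0$, and let $S$ be a finite set of primes with $w(S)>C(1/(de))\,(T+1)$. Only finitely many algebraic numbers $\alpha$ with $h(\alpha)\le T$ lie in some abelian extension $L/K$ with the following properties:*

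- *$[K:\mathbb Q]\le d$;*
- *for every $p\in S$ there is a relation $\tau_{p,1}\cdots\tau_{p,s_p}=1$, with $1\le s_p\le N$, in which every factor is a $(p,e)$-Frobenius element.*

*Proof.* Given such $\alpha$ and $L/K$, define subsets of $\operatorname{Gal}(L/K)$ by
$$\Omega_p=\{\tau_{p,1}\cdots\tau_{p,l}:0\le l<s_p\},\qquad\Omega=\Bigl\{\prod_{p\in S}g_p: g_p\in\Omega_p\Bigr\}.$$
Then $1\in\Omega$ and $|\Omega|\le N^{|S|}$.

By the given relation, for every $g\in\Omega_p$ there is a $(p,e)$-Frobenius element $\tau$ with $\tau g\in\Omega_p$. The group is abelian, so for every $g\in\Omega$ and every $p\in S$ there is a $(p,e)$-Frobenius element $\tau$ with $\tau g\in\Omega$.

By (9), the tuple $(g\alpha)_{g\in\Omega}$ satisfies (b) with $\theta=1/(de)$. It satisfies (a) because conjugate numbers have the same height. Now apply Theorem D for each $n\le N^{|S|}$. ∎

*Proof of Theorem B.* Fix $T\ge0$. The primes $\mathfrak p$ of $k$ whose completion is larger than $\mathbb Q_p$ contribute a finite amount to $\sum(\log N\mathfrak p)/N\mathfrak p$. Moreover, at most $[k:\mathbb Q]$ primes lie above each $p$. Since $\mathcal P$ is thick, there is a finite set $S$ of rational primes with
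$$w(S)>C\Bigl(\frac1{e[K:\mathbb Q]}\Bigr)(T+1)$$
such that each $p\in S$ lies below some $\mathfrak p\in\mathcal P$ with $k_{\mathfrak p}=\mathbb Q_p$.

Put $G=\operatorname{Gal}(L/k)$ and $A=\operatorname{Gal}(L/K)$, and let $g_1,\dots,g_m$ represent $G/A$. The transfer $\operatorname{Ver}:G\to A$ is a continuous homomorphism to an abelian group, so it factors through $\operatorname{Gal}(L\cap k^{\rm ab}/k)$. For $\sigma\in A$ it is given by
$$\operatorname{Ver}(\sigma)=\prod_{l=1}^mg_l\sigma g_l^{-1}.$$

Let $p\in S$, with $\mathfrak p$ as above. Choose a place of $L$ above $\mathfrak p$, and an element $\sigma$ of its decomposition group that induces $z\mapsto z^p$ on the residue field. Since $\mathfrak p$ splits completely in $K$, we have $\sigma\in A$, and every $g_l\sigma g_l^{-1}$ is a $(p,e)$-Frobenius element of $L/K$. By hypothesis, the image of $\sigma$ in $\operatorname{Gal}(L\cap k^{\rm ab}/k)$ has finite order $u_p$. Hence
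$$\Bigl(\prod_{l=1}^mg_l\sigma g_l^{-1}\Bigr)^{u_p}=\operatorname{Ver}(\sigma^{u_p})=1 .$$
Proposition 5, with $d=[K:\mathbb Q]$ and $N=m\max_{p\in S}u_p$, shows that $L$ has only finitely many elements of height at most $T$. ∎

*Proof of Theorem A.*

(3)⇒(1). Choose an open normal abelian subgroup of $\operatorname{Gal}(L/\mathbb Q)$, and let $K$ be its fixed field. The primes that split completely in $K$ and are unramified in $L$ have positive density. Apply Theorem B with $k=\mathbb Q$ and $e=1$.

(2)⇒(3). Let $R$ be the finite set of primes ramified in $L$. By the Kronecker–Weber theorem, $\operatorname{Gal}(L\cap\mathbb Q^{\rm ab}/\mathbb Q)$ is a quotient of $\prod_{\ell\in R}\mathbb Z_\ell^\times$. If it is infinite, it has a quotient isomorphic to some $\mathbb Z_\ell$. The corresponding field is the cyclotomic $\mathbb Z_\ell$-extension.

(1)⇒(2). Let $\mathbb Q_\infty$ be the cyclotomic $\mathbb Z_\ell$-extension. The roots of unity of $\ell$-power order have bounded degree over $\mathbb Q_\infty$. The coefficients of their minimal polynomials over $\mathbb Q_\infty$ are thus sums of boundedly many roots of unity, and have bounded height. There are infinitely many of these polynomials, hence infinitely many coefficients. So no field containing $\mathbb Q_\infty$ has (N). ∎

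*Proof of Corollary 2.* The commutator subgroup of $\operatorname{Gal}(L/k)$ contains the square of every element of $\operatorname{Gal}(L/K)$. Hence $\operatorname{Gal}(L\cap k^{\rm ab}/k)$ has exponent dividing $4$. Every prime unramified in $L$ therefore has finite local degree in $L\cap k^{\rm ab}$, and Theorem B applies.

In both listed examples, $k$ is the maximal totally real subfield of $K$, and complex conjugation acts by inversion. In the first, only finitely many primes ramify. In the second, every split prime is unramified. ∎

*Proof of Theorem C.* Fix $T\ge0$. For $X\ge3$, let $S_X(D)$ be the set of odd primes $p\le X$ with $\left(\frac Dp\right)=1$. Each such prime splits in $\mathbb Q(\sqrt D)$ as $\mathfrak p\overline{\mathfrak p}$ and is unramified in $H_D$. The ideal $(p)$ is trivial in the ring class group, so
$$\operatorname{Frob}_{\mathfrak p}\operatorname{Frob}_{\overline{\mathfrak p}}=1 .$$

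For fixed $X$, consider the discriminants $D$ with
$$w(S_X(D))>C(1/2)\,(T+1).\tag{10}$$
There are only finitely many possibilities for $S_X(D)$. Apply Proposition 5 to each of them, with $d=N=2$ and $e=1$. It shows that the elements of height at most $T$ in all these fields $H_D$ together form a finite set. If moreover $m(D)\le T$, the class number $[H_D:\mathbb Q(\sqrt D)]$ is therefore bounded. Class numbers of imaginary quadratic orders tend to infinity with $|D|$ (Heilbronn), so only finitely many $D$ satisfy both (10) and $m(D)\le T$.

With respect to natural density on the negative discriminants, the events $\left(\frac Dp\right)=1$ for odd $p\le X$ are independent and have probabilities $(p-1)/(2p)$. So the mean of $w(S_X(D))$ tends to infinity with $X$, while its variance is at most $\sum_p(\log p)^2/p^2<\infty$. By Chebyshev's inequality, the density of the $D$ that fail (10) tends to zero as $X\to\infty$. ∎

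## 6. Limits of the method

The proof needs Frobenius congruences at many primes of bounded ramification. It therefore does not decide whether the compositum of *all* ring class fields of an imaginary quadratic field has (N). By Corollary 2, it suffices to keep the conductors prime to a thick set of split primes, and this set may have density zero.

The proof also needs a single automorphism that acts as Frobenius at a fixed positive proportion of the places above $p$. For this reason it does not apply to $\mathbb Q^{(d)}$ when $d\ge3$.
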